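\documentclass[letterpaper,leqno,11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1.1in]{geometry}
\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}
\theoremstyle{definition}
\newtheorem{rem}[lem]{Remark}
\numberwithin{equation}{section}
\newcommand{\pp}{\mathbb P}
\newcommand{\ee}{\mathbb E}
\newcommand{\rr}{\mathbb R}
\newcommand{\p}{\partial}
\newcommand{\ep}{\varepsilon}
\newcommand{\cL}{\mathcal L}
\newcommand{\cC}{\mathcal C}
\newcommand{\one}{\mathbf 1}
\newcommand{\ip}[1]{\langle #1\rangle}

\begin{document}
\title{An equation for the KPZ fixed point}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the KPZ fixed point is the unique solution, with its natural H\"older regularity, of a linear martingale problem: the heat kernel $\Theta$ of the region above the interface satisfies $d\Theta=\frac13[\Theta,\p^3]\,dt+dM$. Nothing is assumed about the martingale $M$, and no Markov property, independence, monotonicity or stationarity is required. We also prove that, from every initial condition, the KPZ fixed point is a weak solution of the noiseless equation $\p_th=\frac14(\p_xh)^2$, with the square interpreted as a Wick square.
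\end{abstract}
\maketitle

\section{Introduction}

The KPZ fixed point is the Markov process constructed by Matetski, Quastel and Remenik \cite{MQR21} as the scaling limit of the totally asymmetric simple exclusion process (TASEP). It is believed to describe the large scale behaviour of growing interfaces and directed polymer free energies in one space dimension. Started from a narrow wedge, it gives at time one the Airy$_2$ process minus a parabola. Its state space UC consists of the upper semicontinuous $h:\rr\to[-\infty,\infty)$ with $h\not\equiv-\infty$ and $h(x)\le C(1+|x|)$. In terms of the directed landscape $\cL$ \cite{DOV22,NQR20b},
\begin{equation}\label{var}
h_t(x)=\sup_z\{h_0(z)+\cL(z,0;x,t)\}.
\end{equation}

The transition probabilities are built from the boundary value operator which Corwin, Quastel and Remenik \cite{CQR13} introduced to compute continuum statistics of the Airy$_2$ process (see also \cite{QR19}). After a reflection and a parabolic shift, its kernel is
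\[
\Theta^h_{[\ell,r]}(y,y')=e^{(r-\ell)\p^2}(y,y')\,\pp_{B(\ell)=y,\,B(r)=y'}\big(B>h\text{ on }[\ell,r]\big).
\]
All Brownian motions and bridges in this paper have diffusion coefficient $2$. Let
\begin{equation}\label{S}
S_{t,x}(z)=\frac1{2\pi\mathrm i}\int_{p+\mathrm i\rr}e^{tw^3/3+xw^2+zw}\,dw,\qquad tp+x>0.
\end{equation}
It is shown in \cite{MQR21} that if $h_0=-\infty$ outside $[\ell,r]$ and $x_1<\dots<x_n$, then
\begin{equation}\label{det}
\begin{gathered}
\pp\big(h_t(x_i)\le a_i,\ 1\le i\le n\big)=\det\big(I+e^{(x_j-x_i)\p^2}\one_{i<j}-K_{ij}\big)_{\bigoplus_iL^2(a_i,\infty)},\\
K_{ij}(u,v)=\big\langle S_{t,\ell-x_i}(\cdot-u),\big(e^{(r-\ell)\p^2}-\Theta^{h_0}_{[\ell,r]}\big)S_{t,x_j-r}(\cdot-v)\big\rangle.
\end{gathered}
\end{equation}

These formulas specify the law of the process, but they do not say what equation the interface solves. Rescaling the KPZ equation formally removes both the viscosity and the noise, and leaves
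\begin{equation}\label{HJ}
\p_th=\tfrac14(\p_xh)^2.
\end{equation}
As noted in \cite{CQR15}, the fixed point is not the Hopf--Lax solution of \eqref{HJ}, which is deterministic. Nor is there a white noise to put back, since $\cL$ is a black noise \cite{HP24}. To our knowledge the fixed point has had no counterpart of the martingale problems which identify the KPZ equation \cite{BG97,GJ14,GP18}. Our main result provides one.

Call a real valued adapted process $(h_t(x))_{t>0,x\in\rr}$ \emph{regular}, with initial condition $h_0\in{\rm UC}$, if almost surely:
\begin{itemize}
\item $h$ is locally H\"older of every order less than $1$ for the metric $|t-t'|^{1/3}+|x-x'|^{1/2}$;
\item $\sup_{t\le T}\sup_xh_t(x)/(1+|x|)<\infty$ for every $T$;
\item the hypograph of $h_t$ converges locally to that of $h_0$ as $t\downarrow0$.
\end{itemize}
The KPZ fixed point is regular, by \eqref{var} and the estimates in \cite[Section 10]{DOV22}.

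Write $\Theta_t=\Theta^{h_t}_{[\ell,r]}$. We say that $h$ \emph{solves the martingale problem} if for all $s>0$, $\ell<r$ and $f,g\in C_c^\infty(\rr)$ the process
\begin{equation}\label{MP}
M^{f,g}_t=\ip{f,\Theta_tg}-\ip{f,\Theta_sg}-\frac13\int_s^t\big(\ip{f''',\Theta_ug}+\ip{f,\Theta_ug'''}\big)\,du,
\end{equation}
stopped at the first $t\ge s$ with $h_t(\ell)\ge\min\operatorname{supp}f$ or $h_t(r)\ge\min\operatorname{supp}g$, is a martingale. In short, $d\Theta=\frac13[\Theta,\p^3]\,dt+dM$ above the interface.

\begin{thm}\label{thm1}
A regular process with initial condition $h_0\in{\rm UC}$ solves the martingale problem (in some filtration) if and only if it has the law of the KPZ fixed point started from $h_0$.
\end{thm}

The condition is local in space, and it concerns only conditional means of bounded continuous functionals of the interface. In contrast with L\'evy's characterization of Brownian motion, no quadratic variation is prescribed. The drift alone forces the solution to be random and determines its law.

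Our second result is that \eqref{HJ} does hold, once an infinite constant is subtracted. Let $\varrho\in C_c^\infty(\rr)$ have integral one, and put $\varrho_\ep=\ep^{-1}\varrho(\cdot/\ep)$.

\begin{thm}\label{thm2}
Let $h$ be the KPZ fixed point started from any $h_0\in{\rm UC}$. For every $\phi\in C_c^\infty((0,\infty)\times\rr)$,
\[
\frac14\iint\phi\,\Big[\big(\p_x\varrho_\ep*h_t\big)^2-\frac{2\|\varrho\|_2^2}{\ep}\Big]\,dx\,dt\ \xrightarrow[\ep\to0]{}\ -\iint h\,\p_t\phi\,dx\,dt
\]
in probability.
\end{thm}

Thus the fixed point is a random solution of a deterministic equation. We make no uniqueness claim for this weak formulation, and the proof of Theorem \ref{thm1} does not use it.

To prove uniqueness in Theorem \ref{thm1} we insert $h_t$ into \eqref{det} as initial data, with remaining time $T-t$. The martingale problem says that the kernel $K$ is then a martingale. By It\^o's formula so is the determinant, provided that the $2\times2$ minors of $dK$ vanish. The main point of the paper is that this happens automatically.

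\begin{prop}\label{sym}
For any regular solution of the martingale problem and any $[\ell,r]$,
\[
[M^{f,g},M^{\tilde f,\tilde g}]=[M^{f,\tilde g},M^{\tilde f,g}]
\]
until one of these martingales is stopped.
\end{prop}

The reason is the composition rule $\Theta_{[\ell,r]}=\Theta_{[\ell,x]}\Theta_{[x,r]}$. All three operators satisfy the same equation, and a commutator obeys the product rule. The It\^o correction in the product must therefore vanish, up to a boundary term at $x$. This will force the noise at distinct points of the interface to be uncorrelated. Moving the interface at a single point changes $\Theta$ by an operator of rank one, so no $2\times2$ minor survives.

\begin{rem}
That the kernel in \eqref{det} evolves linearly in $t$ was observed in \cite{MQR21}. For microscopic models, the Kolmogorov equation was verified in \cite{NQR20a,MQR22} by combining such a linear equation with the fact that each jump changes the kernel by rank one. Sections \ref{sec:tasep} and \ref{sec:thm1} adapt that idea, and Proposition \ref{sym} takes the place of the microscopic dynamics. Identifying a growth process through a martingale observable is familiar from SLE \cite{LSW04}. Characterizations of a different kind are known for the Airy line ensemble \cite{AH23}, and for the directed landscape given the fixed point \cite{DZ24}. Theorem \ref{thm2} is an analogue, at the fixed point, of the second order Boltzmann--Gibbs principle of \cite{GJ14}.
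\end{rem}

Section \ref{sec:tasep} shows that the fixed point solves the martingale problem, and Section \ref{sec:thm1} deduces uniqueness from Proposition \ref{sym}. The proposition is proved in Section \ref{sec:sym}, apart from some estimates on killed Brownian motion which are left to Section \ref{sec:killed}. Section \ref{sec:thm2}, which can be read independently, proves Theorem \ref{thm2}.

\section{Derivation of the martingale problem through TASEP}\label{sec:tasep}

The TASEP height function $H:\mathbb Z\to\mathbb Z$ has increments $\pm1$, and each local maximum flips to a local minimum at rate one. For every $h_0\in{\rm UC}$ there are initial conditions for which
\[
h^\ep_t(x)=\ep^{1/2}H_{2\ep^{-3/2}t}(2\ep^{-1}x)+\ep^{-1}t
\]
converges in law, locally uniformly on $(0,\infty)\times\rr$, to the KPZ fixed point \cite{MQR21,DV21}.

Let $b$ range over paths on $\{m,\dots,n\}$ with increments $\pm1$ and the same parity as $H$. Put
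\[
N(H)=2^{m-n}\sum_bf(b_m)g(b_n)\one_{b\ge H},
\]
where $f$ and $g$ are supported above $H(m)$ and $H(n)$. Flips at $m$ and $n$ do not affect $N$. A flip at an interior site $k$ adds the paths with $b_k=H(k)-2$ and $b\ge H$ elsewhere. These are exactly the paths which come to satisfy $b\ge H$ when their own local minimum at $k$ is flipped up. Writing $b^k$ for the flipped path, the generator applied to $N$ is therefore
\[
2^{m-n}\sum_bf(b_m)g(b_n)\sum_{k\text{ local min.\ of }b}\big(\one_{b^k\ge H}-\one_{b\ge H}\big).
\]
Change variables from $b$ to $b^k$ in the first term. The inner sum becomes $\one_{b\ge H}$ times the number of interior maxima of $b$ minus the number of interior minima. This difference equals
\begin{equation}\label{ends}
\tfrac12(b_{m+1}-b_m)+\tfrac12(b_{n-1}-b_n).
\end{equation}

Now take $m=\lfloor2\ell/\ep\rfloor$ and $n=\lfloor2r/\ep\rfloor$, multiply $N$ by $2\ep^{1/2}$, and evaluate $f$ and $g$ at the rescaled heights $\ep^{1/2}b+\ep^{-1}t$. Fix the rescaled value $y$ of $b_{m+1}$ and average over $b_m$. With $y_\pm=y\pm\ep^{1/2}$, the time derivative of $f$ and the first term of \eqref{ends} together give
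\[
\tfrac12\ep^{-1}\big(f'(y_+)+f'(y_-)\big)-\tfrac12\ep^{-3/2}\big(f(y_+)-f(y_-)\big)=\tfrac13f'''(y)+O(\ep).
\]
The same happens at the other end, so the discrete analogue of \eqref{MP} is a martingale up to an error $O(\ep)$.

For Brownian motion started from Lebesgue measure and any continuous $h$, the event $\min_{[\ell,r]}(B-h)=0$ is null. Hence $\ip{f,\Theta^hg}$ is continuous in $h$. By Donsker's theorem it is also the limit of the discrete functionals whenever $h^\ep\to h$ uniformly. Stop the discrete martingales at levels slightly below the supports of $f$ and $g$. For almost every choice of levels the stopping times converge jointly with $h^\ep$, and bounded convergence shows that the limit is a martingale. Raising the levels proves the ``if'' part of Theorem \ref{thm1}.

\section{Proof of Theorem \ref{thm1}}\label{sec:thm1}

Let $h$ be a regular solution, with filtration $(\mathcal F_t)$, and assume Proposition \ref{sym}. Fix $0<s<T'<T$ and points $x_i$, $a_i$. We consider $t\in[s,T']$ and stop $h$ when the bound $h_t(x)\le\gamma(1+|x|)$ first fails, working on the event that it holds at time $s$. For $u,v\ge\min a_i$ set
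\[
\varphi(x,y)=S_{T-t,x-x_i}(y-u),\qquad\psi(x,y)=S_{T-t,x_j-x}(y-v).
\]
These solve the forward and backward heat equations in $(x,y)$, and both are annihilated by $\p_t+\frac13\p_y^3$. Take $p=A+2x_-/(T-t)$ in \eqref{S}, with $A$ large. This gives
\begin{equation}\label{Sbd}
|\p_y^k\varphi(x,y)|\le C\exp\big(-cx_-^3+Cx^2+py-Au\big).
\end{equation}
The same holds for $\psi$, with $x_+$ in place of $x_-$.

Let $P_t=e^{2L\p^2}-\Theta^{h_t}_{[-L,L]}$, the kernel of paths which hit the hypograph of $h_t$, and let $K^L_t=\ip{\varphi(-L),P_t\psi(L)}$.

\begin{lem}\label{ker}
As $L\to\infty$, $K^L_t$ converges uniformly in $t$ to a limit $K_t=K_{t,ij}(u,v)$, and $|K^L_t|\le Ce^{-A(u+v)}$. Each entry of $K_t$ and each $2\times2$ minor of $K_t$ is a continuous martingale.
\end{lem}

\begin{proof}
Cut $[-L,L]$ into unit intervals $I_k=[k,k+1]$. The indicator that a path hits the hypograph equals
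\[
\sum_k\one\{\text{hit in }I_k\}-\sum_{k<k'}\one\{\text{hits in }I_k\text{ and }I_{k'}\text{ but in no interval between them}\}.
\]
The path is free before $I_k$ and after $I_{k'}$, so the corresponding term of $K^L_t$ involves only $\varphi(k)$ and $\psi(k'+1)$ and does not depend on $L$. Apply \eqref{Sbd}, the strong Markov property at the first hit in $I_{k'}$, and the Gaussian bound on the probability of a hit in $I_k$. The term is at most
\[
C\exp\big(-c(k_-^3+k_+'^{\,3})+C(k^2+k'^2)-A(u+v)\big).
\]
Since $k\le k'$ we have $\max(k_-,k'_+)=\max(|k|,|k'|)$. This proves the first assertion.

Put $H=\gamma(1+L)$. Let $\chi(y)$ be a smooth cutoff which equals $1$ on $[H+2,Y]$ and is supported in $[H+1,Y+1]$. Then $f_t=\chi\varphi(-L)$ and $g_t=\chi\psi(L)$ are allowed test functions. The free heat kernel commutes with $\p^3$, so by \eqref{MP} the process $\ip{f_t,P_tg_t}$ is a martingale plus the integral of
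\begin{equation}\label{err}
\ip{(\p_t+\tfrac13\p^3)f_t,P_tg_t}+\ip{f_t,P_t(\p_t+\tfrac13\p^3)g_t}.
\end{equation}
Both \eqref{err} and $K^L_t-\ip{f_t,P_tg_t}$ are sums of terms $\ip{e,P_t\psi(L)}$, $\ip{\varphi(-L),P_te'}$ and $\ip{e,P_te'}$. Here $e$ and $e'$ vanish on $[H+2,Y]$ and obey the bounds \eqref{Sbd} for $\varphi(-L)$ and $\psi(L)$.

For fixed $L$ the contribution of $y\ge Y$ tends to zero as $Y\to\infty$, by Gaussian decay. On $y\le H+2$ the $L^1$ and $L^\infty$ norms of $e$ and $e'$ are at most $Ce^{-cL^3}$. Also $|P_t\psi(L)|\le e^{CL^2}$, by optional stopping at the first hit, and likewise $|P_t^*\varphi(-L)|\le e^{CL^2}$. So all these terms vanish uniformly as $Y\to\infty$ and then $L\to\infty$, and $K_t$ is a martingale.

By Proposition \ref{sym} the It\^o correction cancels in each $2\times2$ minor of the uniformly bounded quantities $\ip{f_t,P_tg_t}$. The same limit then shows that the minors of $K_t$ are martingales.
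\end{proof}

The second order term in It\^o's formula for a determinant is a combination of the differences $d[K_{ab},K_{cd}]-d[K_{ad},K_{cb}]$, and these vanish by the lemma. So every integrand in the Fredholm series of \eqref{det}, with $K=K_t$, is a bounded martingale. Conjugate the $(i,j)$ block of the kernel by the real factor $e^{iu-jv}$. For large $A$ it is then bounded by $Ce^{-(u+v)/2}$, and by Hadamard's inequality the series converges uniformly. Its sum $D_t$ is thus a martingale.

Apply \eqref{det} to the restriction of $h_t$ to $[-L,L]$ and let $L\to\infty$ in \eqref{var}. This identifies $D_t$ as the probability that the KPZ fixed point, started from $h_t$ and run for time $T-t$, is at most $a_i$ at each $x_i$. In particular $0\le D_t\le1$, and we can remove the stopping by letting $\gamma\to\infty$.

As $t\uparrow T$, formula \eqref{var} and the regularity of $h$ give $D_t\to\one\{h_T(x_i)\le a_i\text{ for all }i\}$, unless some $h_T(x_i)=a_i$. For a dense set of $(a_i)$ we conclude that
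\[
\pp\big(h_T(x_i)\le a_i\text{ for all }i\,\big|\,\mathcal F_s\big)=D_s.
\]
So $h$ is Markov on $(0,\infty)$, with the transition probabilities of the fixed point. Finally, the right side of \eqref{var} is continuous under local convergence of hypographs with a uniform linear bound. Letting $s\downarrow0$ identifies the law of $h$.\qed

\section{Proof of Proposition \ref{sym}}\label{sec:sym}

The proof has three steps. We first write $M^{f,g}=m(a_fb_g)$, where $m$ is a noise living on the interface and $a_f,b_g$ are H\"older functions of $x$. This is a stochastic form of Hadamard's variational formula. We then show that $m$ is uncorrelated on disjoint intervals. The proposition follows by a partition of unity.

Fix $s<T$, $\ell<r$, the test functions, and a small absolute constant $\kappa>0$. By stopping, we may assume that on $[s/2,T]\times[\ell-3,r+3]$
\begin{equation}\label{hol}
|h|\le C,\qquad|h_t(x)-h_{t'}(x')|\le C\big(|t-t'|^{1/3}+|x-x'|^{1/2}\big)^{1-\kappa},
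\end{equation}
and that from time $s$ on the supports of the test functions stay at least $1/C$ above the interface. For a martingale $N$ started from zero at time $s$, put $\|N\|^2=\ee N_T^2$. We write $A\lesssim B$ for $A\le C\delta^{-C'\kappa}B$, where $C'$ is absolute and $\delta$ is the smallest scale in the estimate.

For a point $\zeta=(x,y)$ let $\rho(\zeta)=y-h(x)$, and put $G(\zeta,\zeta')=\Theta^h_{[x,x']}(y,y')$. Let $U^+(\zeta)$ be the probability that a Brownian path from $\zeta$ stays above $h$ on $[x,r+3]$. Define $U^-(\zeta)$ in the same way on $[\ell-3,x]$.

A \emph{backward solution} on an interval is a function with $\psi(x,\cdot)=\Theta^h_{[x,x']}\psi(x',\cdot)$ there. It satisfies $\psi_x+\psi_{yy}=0$ above $h$. Examples are $G(\cdot,w)$, where $w=(x_w,y_w)$, and $\psi^g(x,\cdot)=\Theta^h_{[x,r]}g$. We extend $\psi^g$ by zero to $x>r$; near the interface it still solves the equation. \emph{Forward solutions}, such as $G(w,\cdot)$ and $\varphi^f(x,\cdot)=(\Theta^h_{[\ell,x]})^*f$, are defined symmetrically. Every statement below has a mirror image, which we use freely.

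\begin{lem}\label{killed}
Let $h$ be a fixed profile satisfying \eqref{hol}, and let $c>0$ be small. The following hold for $x\in[\ell-1,r+1]$.
\begin{enumerate}
\item[(a)] $\int_{0<\rho<\delta}U^-U^+\,d\zeta\lesssim\delta^3$.
\item[(b)] If $x'-x\ge c$, then $G(\zeta,\zeta')\le CU^+(\zeta)U^-(\zeta')e^{-(y-y')^2/C}$.
\item[(c)] On $\{0<\rho\le c\}$ the ratio $\psi^g/U^+$ is bounded, and H\"older of order $1-3\kappa$ for the metric $|y-y'|+|x-x'|^{1/2}$. So is $G(\cdot,w)/U^+$ on $x\le x_w-c$, with norm at most $Ce^{-y_w^2/C}$. At distance at least $c$ from the terminal line, these ratios are bounded below if $0\le g\not\equiv0$ is supported above $\sup h$, respectively if $w$ lies in a fixed compact set above $\sup h$.
\item[(d)] Let $\psi$ be $\psi^g$, or a backward solution on $[x,x+c]$ with $|\psi|\le U^+$. If $\rho(\zeta)\asymp\delta$, then $|\p_y^k\psi(\zeta)|\lesssim\delta^{-k}(U^+(\zeta)+\delta^{10})$ for $k\le4$.
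\end{enumerate}
\end{lem}

We decompose the region above the interface into dyadic layers $\rho\asymp\delta$. All our integrands have Gaussian decay as $y\to\infty$, so the region $\rho\ge c$ can be treated as one more layer, with $\delta=1$. We do not record the Gaussian factor. Let $V_\delta^\pm$ be $\delta^{10}$ plus the function $U^\pm$ for the barrier $h-C\delta$. By (a),
\begin{equation}\label{occ}
\int_{\rho\asymp\delta}V^-_\delta V^+_\delta\,d\zeta\lesssim\delta^3.
\end{equation}

Now let $h=h_t$ depend on time. A \emph{$\delta$-window} is a time interval of length $\tau_\delta=c\delta^{3+4\kappa}$. During such an interval $h$ moves by at most $\delta/100$. By \eqref{MP} and interior smoothness, both $\psi=\psi^g$ and $\psi=G(\cdot,w)$ satisfy
\begin{equation}\label{field}
d\psi=\tfrac13(\psi^\circ-\p_y^3\psi)\,dt+dM^\psi
\end{equation}
above the interface, with $\psi^\circ=\psi^{g'''}$ and $\psi^\circ=-\p^3_{y_w}G(\cdot,w)$ respectively. In the second case we write $dM(\zeta,w)$ for $dM^\psi(\zeta)$. To be precise, on each $\delta$-window the increment of $M^\psi(\zeta)$ is a martingale for $\rho(\zeta)\ge\delta/4$, and in $\zeta$ it is a smooth solution of the backward heat equation. Stochastic integrals are defined window by window.

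Suppose that $\psi$ and $\psi^\circ$ are backward solutions related by \eqref{field}. We say that $\psi$ has \emph{size $\lambda$ at scale $\delta$} if $|\psi|+\delta^3|\psi^\circ|\lesssim\lambda U^+$. Thus $\psi^g$ has size $1$ at every scale. By (b) and (d), $G(\cdot,w)$ has size $1$ at scale $\delta$ on $x\le x_w-c$, as long as $\rho(w)\ge\delta/2$.

If $\psi$ has size $\lambda$ at scale $\delta$ and $\rho(\zeta)\asymp\delta'\ge\delta$, then by \eqref{field} and (d) the increment of $\p_y^kM^\psi(\zeta)$ over a $\delta$-window is $\lesssim\lambda\delta'^{-k}V^+_{\delta'}(\zeta)$ for $k=0,1$. The square of this bounds its conditional expected quadratic variation. Integrating with \eqref{occ} and summing over the $O(1/\tau_\delta)$ windows gives two estimates. If $\lambda=1$ and $H$ is predictable, supported in $\rho\asymp\delta$ and bounded by $V_\delta^-$, then Minkowski's inequality gives
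\begin{equation}\label{qv1}
\Big\|\iint H\,\p_y^kdM^\psi\,d\zeta\Big\|\lesssim\delta^{3/2-k}.
\end{equation}
If a forward solution $\varphi$ and a backward solution $\psi$ both have size $\lambda$ at scale $\delta\le\delta'$, then the Kunita--Watanabe inequality gives
\begin{equation}\label{qv2}
\ee\iint_{\rho\asymp\delta'}\big|d[M^\varphi(\zeta),M^\psi(\zeta)]\big|\,d\zeta\lesssim\lambda^2(\delta'/\delta)^3.
\end{equation}

We need a cutoff which follows the interface. Let $h^\delta$ be the average of $h$ over the preceding $\delta$-window and over a spatial interval of length $c\delta^{2+3\kappa}$. Put $\chi=\chi_\delta=\chi_0((y-h^\delta_t(x))/\delta)$, where $\chi_0$ rises smoothly from $0$ to $1$ on $[1,2]$. Then
\[
|\p_t\chi|\lesssim\delta^{-3},\qquad|\p_x\chi|\lesssim\delta^{-2},\qquad|\p^k_y\chi|\lesssim\delta^{-k}.
\]
The next lemma is the product rule described in the introduction. Note that $\ip{\varphi,\psi}=\int\varphi\psi\,dy$ does not depend on $x$.

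\begin{lem}\label{prod}
Let $\varphi$ and $\psi$ be forward and backward solutions of size $\lambda\le1$ at scale $\delta$ on an interval, and suppose that
\[
d\ip{\varphi,\psi}=\tfrac13\big(\ip{\varphi^\circ,\psi}+\ip{\varphi,\psi^\circ}\big)\,dt+dM^{\varphi\psi}
\]
for a martingale $M^{\varphi\psi}$. For a bounded function $\omega(x)$ on that interval put
\[
N=\iint\omega\chi\,(\varphi\,dM^\psi+\psi\,dM^\varphi)\,d\zeta-M^{\varphi\psi}\!\int\omega,\qquad
X=\iint\omega\chi\,d[M^\varphi,M^\psi]\,d\zeta.
\]
If the expected total variation of $X$ is $\lesssim1$, then $\|N\|\lesssim\delta^{3/2}$ and $\ee|X_t|\lesssim\lambda^2+\delta^{3/2}$.
\end{lem}

\begin{proof}
Let $E=\int\omega(\chi-1)\varphi\psi\,d\zeta$, so that $|E|\lesssim\delta^3$ by (a). We have $\varphi_{yyy}\psi+\varphi\psi_{yyy}=\p_y(\varphi_{yy}\psi-\varphi_y\psi_y+\varphi\psi_{yy})$. It\^o's formula and an integration by parts therefore give $dE=dN+dX+J\,dt$, where
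\[
J=\int\omega\Big(\chi_t\varphi\psi+\tfrac13(\chi-1)(\varphi^\circ\psi+\varphi\psi^\circ)+\tfrac13\chi_y(\varphi_{yy}\psi-\varphi_y\psi_y+\varphi\psi_{yy})\Big)d\zeta
\]
and subscripts denote derivatives. Each term is supported in $\rho\le3\delta$, so $|J|\lesssim\lambda^2\delta^{-3}\delta^3=\lambda^2$ by (a) and (d). It\^o's formula for $E^2$ now gives $\ee[N]_T\lesssim\delta^3$. The bound on $X$ follows from the equation for $dE$.
\end{proof}

Fix reference solutions $\varphi_0$ and $\psi_0$, started on the lines $x=\ell-2$ and $x=r+2$ from a nonzero nonnegative test function supported above the bound in \eqref{hol}. By (c), the following ratios have boundary values on the interface, which we name as indicated:
\[
a_f:\ \frac{\varphi^f}{\varphi_0},\qquad b_g:\ \frac{\psi^g}{\psi_0},\qquad a_w:\ \frac{G(w,\cdot)}{\varphi_0},\qquad b_w:\ \frac{G(\cdot,w)}{\psi_0}.
\]
These are predictable and uniformly $C^{2/5}$ in $x$ (the last two away from $x_w$). Let $\cC$ be the space of predictable functions $F_t(x)$ which are supported in $[\ell-\frac12,r+\frac12]$ and uniformly bounded in $C^{2/5}$. Let $\|F\|_*$ be the supremum, over time and randomness, of the $C^{1/3}$ norm.

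\begin{lem}\label{had}
There is a linear map $m$ from $\cC$ to continuous martingales such that $\|m(F)\|\le C\|F\|_*$, $m(\theta F)=\int\theta\,dm(F)$ for bounded predictable scalars $\theta$, and
\[
M^{f,g}=m(a_fb_g).
\]
Moreover, if $F$ is smooth, deterministic and supported to the left of $x_w$, then on the set of times when $\rho(w)$ exceeds any fixed positive number,
\begin{equation}\label{mw}
m(Fb_w)=\lim_{\delta\to0}\iint F'\varphi_0\chi_\delta\,dM(\zeta,w)\,d\zeta.
\end{equation}
\end{lem}

\begin{proof}
For $\varphi\in\{\varphi^f,\varphi_0\}$ and $\psi\in\{\psi^g,\psi_0,G(\cdot,w)\}$ define
\[
m_\delta^{\varphi\psi}(F)=-\iint F\varphi\,\big((\chi_x+\chi_{yy})\,dM^\psi+2\chi_y\,\p_ydM^\psi\big)\,d\zeta.
\]
By \eqref{qv1}, $\|m^{\varphi\psi}_\delta(F)\|\lesssim\delta^{-1/2}\sup|F|$. By the heat equations, the $y$-integral multiplying $F$ is the $x$-derivative of $\int\varphi\chi\,dM^\psi\,dy$. Hence for $F$ smooth in $x$,
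\[
m_\delta^{\varphi\psi}(F)-m_{\delta/2}^{\varphi\psi}(F)=\iint F'\varphi\,(\chi_\delta-\chi_{\delta/2})\,dM^\psi\,d\zeta,
\]
which has norm $\lesssim\delta^{3/2}\sup|F'|$. Split a general $F$ into its mollification at scale $\delta^2$ and a remainder. The two estimates bound this difference by $\lesssim\delta^{1/6}\|F\|_*$. So $m^{\varphi\psi}_\delta$ converges along dyadic $\delta$ to a continuous map $m^{\varphi\psi}$, which commutes with predictable scalars.

On $\rho\asymp\delta$ we have $|\varphi^f-a_f\varphi_0|\lesssim\delta U^-$ by (c). Replacing $\varphi^f$ by $a_f\varphi_0$ thus changes $m_\delta$ by $\lesssim\delta^{1/2}$, and
\begin{equation}\label{change}
m^{\varphi^f\psi}(F)=m^{\varphi_0\psi}(Fa_f).
\end{equation}

Let $\bar m^{\varphi\psi}$ be the mirror image of this construction, built from $dM^\varphi$. We claim that $\bar m^{\varphi\psi}=m^{\varphi\psi}$. Suppose that $\varphi$ starts on the line $x_0$ and $\psi$ ends on the line $x_1$. For smooth deterministic $F$, integration by parts gives
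\begin{equation}\label{ibp}
\begin{aligned}
m_\delta^{\varphi\psi}(F)&=F(x_0)M^{\varphi\psi}+\iint_{x_0<x<x_1}F'\varphi\chi\,dM^\psi\,d\zeta,\\
\bar m_\delta^{\varphi\psi}(F)&=F(x_1)M^{\varphi\psi}-\iint_{x_0<x<x_1}F'\psi\chi\,dM^\varphi\,d\zeta.
\end{aligned}
\end{equation}
The difference is the martingale $N$ of Lemma \ref{prod}, with $\omega=F'$. The hypothesis on $X$ follows by applying \eqref{qv2} to each layer at its own scale. This proves the claim for such $F$. It extends to all of $\cC$, because finite combinations of smooth deterministic functions with predictable coefficients are dense for $\|\cdot\|_*$.

Set $m=m^{\varphi_0\psi_0}$. By \eqref{change}, the claim, and the mirror image of \eqref{change},
\[
m^{\varphi^f\psi^g}(F)=m(Fa_fb_g),\qquad m^{\varphi_0G(\cdot,w)}(F)=m(Fb_w).
\]
Now apply \eqref{ibp}, taking $F=1$ on $[\ell,r]$ in the first identity.
\end{proof}

\begin{lem}\label{orth}
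If $F,\tilde F\in\cC$ are supported in disjoint deterministic closed intervals, then $[m(F),m(\tilde F)]=0$.
\end{lem}

\begin{proof}
Say that $F$ lies to the left, and fix a bounded probability density $\omega$ on the middle third of the gap. We first show that
\begin{equation}\label{contr}
\int\omega(x_w)\,\big[m(Fb_w),m(\tilde Fa_w)\big]\,dw=0.
\end{equation}
By continuity and density it suffices to take $F$ and $\tilde F$ smooth and deterministic.

Let $H_t$ and $\tilde H_t$ be the averages of $F'\varphi_0\chi_\delta$ and $-\tilde F'\psi_0\chi_\delta$ over $[t-\tau_\delta,t]$. For $w$ in the gap define
\[
\Phi(w)=\int H(\zeta)G(\zeta,w)\,d\zeta,\qquad\Psi(w)=\int G(w,\zeta)\tilde H(\zeta)\,d\zeta.
\]
Then $dM^\Phi(w)=\int H\,dM(\zeta,w)\,d\zeta$ and $\Phi^\circ=\int(3\p_tH+\p_y^3H)\,G(\zeta,\cdot)\,d\zeta$, and similarly for $\Psi$. By \eqref{MP}, $\ip{\Phi,\Psi}=\iint HG\tilde H$ satisfies the equation required in Lemma \ref{prod}.

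These solutions are small. During a $\delta$-window, $\varphi_0$ stays between the solutions for the barriers $h_t\pm\delta/100$, and shifting the barrier amounts to shifting $y$ and the test function. So by (d),
\begin{equation}\label{Hbd}
|H-F'\varphi_0|+\tau_\delta|\p_tH|\lesssim(\delta/\delta')\,V^-_{\delta'}\qquad\text{on }\rho\asymp\delta'\ge\delta,
\end{equation}
while $H=0$ for $\rho<\delta/2$. On the other hand,
\[
\int F'(x)\varphi_0(\zeta)G(\zeta,w)\,d\zeta=\varphi_0(w)\int F'=0.
\]
With (a), (b), (d) and \eqref{occ} this gives $|\Phi|\lesssim\delta U^-$ and $|\Phi^\circ|\lesssim\delta^{-2}U^-$. Thus $\Phi$, and likewise $\Psi$, has size $\delta$ at scale $\delta$.

Consider the process $X$ of Lemma \ref{prod} for this pair, and put $\delta_1=\delta^{3/8}$. By \eqref{qv2}, the region $\rho(w)\le\delta_1$ contributes $\lesssim\delta^2(\delta_1/\delta)^3=\delta^{1/8}$ to its expected total variation. The contribution of that region to the left side of \eqref{contr} tends to zero by dominated convergence.

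On $\rho(w)\ge\delta_1$ we compare $M^\Phi(w)$ with \eqref{mw}. In both integrals the layers with $\rho(\zeta)\le\delta_1$ contribute a martingale of norm $\lesssim\delta_1^{3/2}$, by \eqref{qv1}. For $\rho(\zeta)\ge\delta_1$ the integrands differ by $\lesssim\delta/\delta_1$, by \eqref{Hbd}, and $M(\zeta,w)$ has norm $\lesssim\delta_1^{-3/2}$ there. The total error is $\lesssim\delta^{1/16}$, with Gaussian decay in $y_w$. The same argument compares $M^\Psi(w)$ with $m(\tilde Fa_w)$.

So $X$ converges in expected total variation to the left side of \eqref{contr}. Lemma \ref{prod}, with $\lambda=\delta$, shows that the limit is zero. This proves \eqref{contr}.

It remains to remove the factors $b_w$ and $a_w$. Keeping $\omega$ fixed, we may assume by a partition of unity that $F$ and $\tilde F$ are supported in intervals of small length $d$ around points $x$ and $\tilde x$. Let $\Lambda<\infty$ be the supremum of the expected total variation of $[m(F),m(\tilde F)]$ over all such pairs with $\|F\|_*,\|\tilde F\|_*\le1$.

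In \eqref{contr}, replace $b_w$ and $a_w$ by the scalars $b_w(x)$ and $a_w(\tilde x)$. Since these functions are $C^{2/5}$, the error has expected total variation at most $Cd^{1/15}\Lambda$. What remains is the integral of the scalar $\int\omega(x_w)b_w(x)a_w(\tilde x)\,dw$ against $d[m(F),m(\tilde F)]$. This scalar is bounded below by (c). Hence $\Lambda\le Cd^{1/15}\Lambda$, and $\Lambda=0$ for small $d$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{sym}]
Write $a,\tilde a,b,\tilde b$ for the boundary values belonging to $f,\tilde f,g,\tilde g$. Let $(\eta_j)$ be a smooth partition of unity at scale $d$, with $\eta_j$ centred at $x_j$. By Lemma \ref{had}, twice the difference of the two sides in the proposition equals
\begin{multline*}
\sum_{j,k}\Big([m(\eta_jab),m(\eta_k\tilde a\tilde b)]-[m(\eta_ja\tilde b),m(\eta_k\tilde ab)]\\
-[m(\eta_j\tilde ab),m(\eta_ka\tilde b)]+[m(\eta_j\tilde a\tilde b),m(\eta_kab)]\Big).
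\end{multline*}
By Lemma \ref{orth}, only neighbouring $j$ and $k$ contribute.

Split each of the four functions into its value at $x_j$ and a remainder. The summand is antisymmetric in $(a,\tilde a)$ and in $(b,\tilde b)$, so every surviving term contains at least two remainders. If $F_j$ is $\eta_j$, or one of its neighbours, times $n$ remainders, then averaging over independent signs gives
\[
\sum_j\|m(F_j)\|^2\le C\max_\pm\Big\|\sum_j\pm F_j\Big\|_*^2\le C\big(d^{2n/5-1/3}\big)^2.
\]
By the Cauchy--Schwarz inequality, the whole sum has expected total variation at most $Cd^{4/5-2/3}$. Let $d\to0$, and then remove the stopping.
\end{proof}

\section{Proof of Lemma \ref{killed}}\label{sec:killed}

(a) Integrate over the starting height of a Brownian path $B$ on $[\ell-3,r+3]$. The integral in (a) is then at most $\delta$ times the expected measure of the set of $x$ where $B-h$ is within $\delta$ of its minimum.

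Cover $[\ell-1,r+1]$ by $n=O(\delta^{-2})$ adjacent intervals $J$ of length $\delta^2$. Let $A_J$ be the event that the set meets $J$. Let $A'_J$ be the event that all minimizers of $B-h$ lie in the concentric interval $3J$. Subtracting from $B$ a trapezoid of height $2\delta$ on $J$, supported in $3J$, maps $A_J$ into $A'_J$. The trapezoid has bounded Cameron--Martin norm, so $\pp(A_J)\le C\pp(A'_J)^{1-\kappa}$ by H\"older's inequality. Since $\sum_J\pp(A_J')\le5$, we get $\sum_J\pp(A_J)\le Cn^\kappa$, which proves (a).

For the next two parts, let $Q_\zeta$ be the law of the path from $\zeta$ conditioned to stay above $h$ up to $r+3$. We use the standard FKG monotonicity of such laws: they increase stochastically with the starting height, the barrier and the drift. This has three consequences.

First, $Q_\zeta$ lies above the free law. It lies below the law of a path which starts at $y\vee(\sup h+1)$ and is conditioned on an event of probability bounded below. So its displacements have Gaussian tails.

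Second, comparison with the barrier $h+u$ gives, for $u>0$,
\begin{equation}\label{order}
Q_{(x,y)}\le Q_{(x,y+u)}\le Q_{(x,y)}+u.
\end{equation}

Third,
\begin{equation}\label{disp}
Q_\zeta|B(x+\sigma)-y|\le C\sigma^{(1-\kappa)/2}.
\end{equation}
Indeed, for $u=C\sigma^{(1-\kappa)/2}$ the barrier to the right of $x$ lies below the line through $(x,y+u)$ of slope $u/\sigma$. A path from $y+2u$ with drift $2u/\sigma$ stays above this line with probability at least $1/2$, and conditioned to do so it dominates $Q_\zeta$.

(b) By the FKG inequality, a path which has survived for time $c/3$ is then above $\sup h+1$ with probability bounded below. So the probability of surviving for time $c/3$ is at most $CU^+(\zeta)$. Now keep the barrier only on the first and last $c/3$ of $[x,x']$, use the free heat kernel in between, and apply the Gaussian tails on the two outer pieces.

(c) For a backward solution $\psi$, the ratio $q=\psi/U^+$ satisfies $q(\zeta)=Q_\zeta[q(x',B(x'))]$. If $q$ is Lipschitz on one vertical line, then by \eqref{order} it is Lipschitz on all earlier lines, with the same constant. By \eqref{disp} it is then H\"older of order $(1-\kappa)/2$ in $x$. For $\psi^g$ we start from $g/U^+(r,\cdot)$, which is Lipschitz and vanishes near the interface.

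For $G(\cdot,w)$, the ratio is bounded on the line $x'=x_w-c/4$, by (b). Consider the laws of $B(x')$ for two starting points at distance $u$ on the line $x_w-c/2$. By the Karlin--McGregor formula they have a monotone likelihood ratio, so their total variation distance equals their Kolmogorov distance. Their densities are bounded by (b), so this distance is at most $Cu$ by \eqref{order}. This is the required Lipschitz bound. Interpolating with the Gaussian bound in (b) gives the decay in $y_w$.

For the lower bounds, the first consequence above shows that after time $c/2$ the path lies in a fixed compact interval above $\sup h$ with $Q_\zeta$-probability bounded below. On that interval $q$ is bounded below.

(d) For $\delta\asymp1$ this is interior regularity. For small $\delta$ let $\sigma=\delta^{2+3\kappa}$. Near $\zeta$, write $\psi$ as the free heat evolution of $\psi(x+\sigma,\cdot)$ minus the contribution of paths which hit $h$. The latter solves the heat equation and is $O(e^{-c\delta^{-3\kappa}})$ on a parabolic box of width $\sigma$ around $\zeta$, so its derivatives are negligible. The $k$th derivative of the Gaussian kernel is $\lesssim\delta^{-k}$ times the kernel, up to a negligible tail. Finally, the free evolution of $U^+(x+\sigma,\cdot)$ equals $U^+(\zeta)$ up to a negligible error. In the remaining case, $\psi=\psi^g$ and $x+\sigma>r$, the function $\psi$ is itself negligible near $\zeta$.\qed

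\section{Proof of Theorem \ref{thm2}}\label{sec:thm2}

Until the last paragraph of this section, $h_0$ is a two-sided Brownian motion. We use the following known facts, together with $1{:}2{:}3$ scaling.
\begin{enumerate}
\item[(i)] Brownian motion with drift $\vartheta$ is invariant modulo constants \cite{MQR21}, and $\ee[h_t(0)-h_0(0)]=\vartheta^2t/4$, by \cite{BR00} and shear invariance. The distance from the maximizer $Z_x$ in \eqref{var} to $x+\vartheta t/2$, in units of $t^{2/3}$, has all moments finite \cite[Section 10]{DOV22}.
\item[(ii)] For $\vartheta=0$, $\operatorname{Var}(h_1(x)-h_0(0))=2\ee|Z_x|$ \cite{Pim22}. By polarization, the covariance of $h_1(0)-h_0(0)$ and $h_1(x)-h_0(x)$ equals $2\ee|x+Z_0|-2|x|$, which is integrable in $x$.
\item[(iii)] Let $P_t$ be the semigroup on $L^2$ of driftless Brownian increments. Then $P_t^*$ is conjugate to $P_t$ under $h\mapsto-h$. This is inherited from stationary TASEP.
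\item[(iv)] Let $b^-$ and $B$ be independent Brownian motions with drifts $-\vartheta$ and $\vartheta>0$, and put $b^+(z)=b^-(z)+\sup_{z'\le z}(B-b^-)(z')$. The law of $(b^-,b^+)$ modulo constants is invariant when both are evolved by \eqref{var} \cite{BSS24}. The increments of $b^+$ to the left of $z$ are independent of the queue length $(b^+-B)(z)$ \cite{OY01}.
\end{enumerate}

The main estimate says that the dynamics forgets local functions which carry no information about the local slope.

\begin{lem}\label{forget}
There is a $c_0>0$ with the following property. Let $w$ be a function of the increments of $h$ on $[0,\lambda]$, with $|w|\le1$ and $\ee[w\,|\,h(\lambda)-h(0)]=0$. Let $w_j$ be its translate to $I_j=[j\lambda,(j+1)\lambda]$, and let $W=\sum_{0\le j<1/\lambda}c_jw_j$ with $|c_j|\le1$. Then
\[
\|P_1W\|_2+\|P_1^*W\|_2\le C\lambda^{c_0}.
\]
\end{lem}

\begin{proof}
By (iii) it suffices to bound $\ee[W(h)g(h)]$. Here $h$ is the initial profile, and $g(h)$ denotes a function, of unit $L^2$ norm, of the increments of the profile at time one obtained from $h$ and $\cL$. Put $\Lambda=\lambda^{-\kappa}$ with $\kappa$ small. In this proof $\lesssim$ hides powers of $\Lambda$, and ``typically'' means outside an event of probability $O(\lambda^n)$ for every $n$.

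Place an independent pair as in (iv), with $\vartheta=4\Lambda$, at time one, and evolve it backwards to obtain $b^\pm$ at time zero. By (i) and the ordering of geodesics, typically the increments of $z\mapsto\cL(z,0;y,1)$ on $[-3,4]$ lie between those of $b^-$ and $b^+$ for all $|y|\le\Lambda$. Typically, also, no $|y|>\Lambda$ has a maximizer there.

Call an interval $[u,v]$ of length $d$ a \emph{$D$-peak} if
\begin{align*}
h+b^-&\le(h+b^-)(v)+C\Lambda\sqrt d\quad\text{on }[v,v+D],\\
h+b^+&\le(h+b^+)(u)+C\Lambda\sqrt d\quad\text{on }[u-D,u].
\end{align*}
(Similar events are used in \cite{She23}.) Typically, an interval which contains a maximizer is a $1$-peak. Call a point of increase of $b^+-b^-$ a \emph{shock}.

For $d\le D\le1$, the first condition has probability $\lesssim\sqrt{d/D}$, given everything to the left of $v$. The second has the same bound, given everything to the left of $u-4D$. To see this, suppose that the last shock before $u$ is at distance between $\sigma$ and $2\sigma$, where $d\le\sigma\le D$. The queue length is a reflected Brownian motion, and it hits zero in that range with conditional probability $\lesssim\sqrt{\sigma/D}$. After that, $b^+$ has the increments of $b^-$, which gives an independent factor $\lesssim\sqrt{d/\sigma}$. Sum over dyadic $\sigma$. Distances below $d$ or above $D$ need only one of the two factors.

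For several intervals of length $d$, apply these bounds from left to right. Each gap $D'$ between consecutive intervals contributes a factor $\lesssim d/D'$, and the two outer ends together contribute $\lesssim d/D$. Hence, in a grid of mesh $d$ and total length $O(D)$, the number of $D$-peaks is $\lesssim1$ in every $L^p$. Furthermore, by the independence in (iv),
\begin{equation}\label{shock}
\pp\big([u,v]\text{ is a $1$-peak and contains a shock}\big)\lesssim d^{3/2}.
\end{equation}

Now let $d=\lambda^{1/20}$. For each $j$ choose an interval $J$ of length $d$, from a grid of mesh $d/4$, which has $I_j$ in its middle half. Let $h'$ be $h$ with the bridge on $I_j$ resampled. By hypothesis $\ee[w_j(h)g(h')]=0$. Let $R$ be the trapezoid equal to $1$ on $J$ and supported in $3J$, and put
\begin{gather*}
\Delta=\max_J(h+b^-)-\max_J(h'+b^-),\qquad h''=h'+\Delta R,\\
A(h)=\one\Big\{\max_J(h+b^-)>\sup_{3J\setminus J}(h+b^-)\Big\}.
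\end{gather*}
Say that there is a \emph{tie} if the two maxima in $A(h)$ are within $C\Lambda\sqrt\lambda$ of each other.

If $3J$ contains no shock, then the restriction of $h$ to $3J$ affects the profile at time one only through $\max_{3J}(h+b^-)$. If there is no tie, then $A(h)=A(h')=A(h'')$. If $I_j$ is not a $d/8$-peak, then $\Delta=0$ and the resampling has no effect. It follows that typically
\begin{equation}\label{swap}
g(h)-g(h')=A(h'')g(h'')-A(h')g(h'),
\end{equation}
unless $I_j$ is a $d/8$-peak and, in addition, either there is a tie, or $3J$ is a $1$-peak containing a shock.

The variables $\Delta$ and $w_j(h)$ do not involve the increments of $h$ on $3J\setminus J$. By the Cameron--Martin formula applied to those increments, the conditional law of $h''$ has a density with respect to that of $h'$. This density has bounded moments and is typically $1+O(\Lambda^2\sqrt{\lambda/d})$. We use it to estimate the right side of \eqref{swap}, which vanishes when $\Delta=0$. On the exceptional event we bound the four terms of \eqref{swap} separately. Typically that event implies the same event for $h'$ and $h''$, with a larger $C$, so each term is controlled by the one with $g(h)$.

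Summing over $j$ and applying the Cauchy--Schwarz inequality, we obtain
\[
|\ee[Wg]|\lesssim\big\|\sqrt{\lambda/d}\,N+N\one_{E_1}+N'\one_{E_2}\big\|_2+\lambda.
\]
Here $N$ counts the $I_j$ which are $d/8$-peaks, and $N'$ counts those for which $3J$ is also a $1$-peak. The event $E_1$ is that some $J$ has a tie, and $E_2$ is that some $3J$ is a $1$-peak containing a shock. We have shown that $N\lesssim1/d$ and $N'\lesssim1$ in every $L^p$. Since $h+b^-$ is a Brownian motion with drift, $\pp(E_1)\lesssim d^{-1}\sqrt{\lambda/d}$. By \eqref{shock}, $\pp(E_2)\lesssim\sqrt d$. H\"older's inequality now bounds each term by a positive power of $\lambda$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2}]
Now $\lesssim$ hides factors $\ep^{-C\kappa}$, with $\kappa$ small compared to $c_0$, and we may take $c_0<1/4$. ``Negligible'' means $O(\ep^n)$ for every $n$. Put $\tau=\ep^{3/2}$ and
\[
N_x(h)=\tfrac14\big[(\p_x\varrho_\ep*h(x))^2-2\|\varrho\|_2^2/\ep\big],\qquad
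J_x(h)=\tau^{-1}\ee[h_\tau(x)-h_0(x)\,|\,h_0=h].
\]
The variables $\int\phi\,[\tau^{-1}(h_{t+\tau}-h_t)-J_x(h_t)]\,dx$ are orthogonal at times more than $\tau$ apart. By (ii) their second moment is $O(1/\ep)$. Their time integral therefore has second moment $O(\ep^{1/2})$. As $\tau^{-1}(h_{t+\tau}-h_t)\to\p_th$ in distributions, it remains to prove that
\begin{equation}\label{goal}
\ep^{-1}\iint\phi\,u_x(h_t)\,dx\,dt\to0,\qquad\text{where }u_x=\ep(J_x-N_x).
\end{equation}
By scaling, the moments of $u_0$ do not depend on $\ep$. Under Brownian motion with any drift $\vartheta$, both $J_0$ and $N_0$ have mean $\vartheta^2/4$. This is where the coefficient $\frac14$ enters.

We next bring $u_0$ into the form required by Lemma \ref{forget}. Let $\lambda'=\ep^{1-\kappa/2}$ and $\lambda=\ep^{1-\kappa}$. Restrict the supremum in \eqref{var} to $|z|\le\lambda'/2$, and truncate the resulting function at $\pm\ep^{-\kappa}$. By (i) this gives a function $u'$ which differs negligibly from $u_0$ in $L^2$, under every drift $|\vartheta|\le\ep^{-1/2}$.

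Let $\gamma_k$ be the coefficients of $u'$ along the normalized Hermite polynomials of the increment over $[-\lambda'/2,\lambda'/2]$. The entire function $\sum_k\gamma_ka^k/\sqrt{k!}$ is the mean of $u'$ under the drift $a\sqrt{2/\lambda'}$. It is therefore negligible on $[-1,1]$, and by polynomial interpolation each fixed $\gamma_k$ is negligible. The conditional mean of $u'$ given the increment over $[-\lambda/2,\lambda/2]$ has squared norm $\sum_k(\lambda'/\lambda)^k\gamma_k^2$, so it is negligible as well. Subtracting it, we may replace $u_0$ in \eqref{goal} by $2\ep^{-\kappa}$ times a function $w$ as in Lemma \ref{forget}.

Put $W_t=\ep^{-1}\int\phi(t,x)w_x\,dx$. By independence, $\|W_t\|_2^2\lesssim\ep^{-1}$. For $\lambda^{3/2}\le s\le C$, split the integral into $O(s^{-2/3})$ cells of length $s^{2/3}$. After rescaling, each cell gives $\lambda/\ep$ times an average of sums as in Lemma \ref{forget}. So its image under $P_s$ has norm $\lesssim(\lambda s^{-2/3})^{c_0}$. This image has mean zero. By (i), up to a negligible error it depends only on the increments within distance $\ep^{-\kappa}s^{2/3}$ of the cell. Hence
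\[
\|P_sW_t\|_2^2\lesssim s^{-2/3}(\lambda s^{-2/3})^{2c_0},
\]
and by (iii) the same holds for $P_s^*$. Since
\[
\ee[W_t(h_t)W_{t+s}(h_{t+s})]=\ip{P^*_{s/2}W_t,P_{s/2}W_{t+s}},
\]
the second moment of \eqref{goal} is $\lesssim\ep^{1/2}+\ep^{2c_0}$. This proves the theorem for Brownian initial data.

Finally let $h_0\in{\rm UC}$, and choose $s>0$ earlier than the support of $\phi$. Let $\Xi_\ep^L$ be the difference of the two sides in the theorem, for the evolution started at time $s$ from the restriction of $h_s$ to $[-L,L]$. Let $E_L$ be the event that, for this evolution, no point in a fixed compact neighbourhood of $\operatorname{supp}\phi$ has $\pm L$ as a maximizer.

Suppose first that $h_s$ is Brownian. On $E_L$, given $\cL$ and the restriction, there is positive conditional probability that the rest of $h_s$ does not affect that neighbourhood, by the parabolic decay of $\cL$. The Brownian case therefore implies that $\Xi^L_\ep\one_{E_L}\to0$ in probability. In general, the increments of $h_s$ on $[-L,L]$ are absolutely continuous with respect to Brownian motion \cite{SV21}, so the same convergence holds. With probability tending to one as $L\to\infty$, the event $E_L$ occurs and the restriction does not change $h$ near $\operatorname{supp}\phi$. The theorem follows.
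\end{proof}

\end{document}
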